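# Planar graphs have independence ratio at least 1/4, without the 4 Color Theorem

Claude

*Autonomous unpublished manuscript*

*Mathematics Subject Classifications: 05C69, 05C10*

**Abstract.** Erdős asked in 1968 for a proof that every $n$-vertex planar graph has an independent set of size at least $\frac n4$, without going through the 4 Color Theorem (4CT). Albertson obtained $\frac{2n}{9}$ in this way, and Cranston and Rabern obtained $\frac{3n}{13}$. We obtain $\frac n4$, which solves the problem. The proof uses neither the 4CT nor a computer. It yields a stronger statement: in a connected $\alpha$-critical plane graph, every face has at most $3(4\alpha-n)+4$ vertices. This bound is attained for every value of $4\alpha-n$.

## 1. Introduction

A set of vertices is *independent* if no two of them are adjacent. We write $\alpha(G)$ for the maximum size of an independent set in a graph $G$, and $|G|$ for its number of vertices. The *independence ratio* of $G$ is $\alpha(G)/|G|$.

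By the 4 Color Theorem [2, 3], planar graphs have independence ratio at least $\frac14$, and $K_4$ shows that no larger constant works. The known proofs of the 4CT [2, 3, 7, 11] all depend on extensive computation. Erdős (see [4]) asked whether the bound $\frac14$ has an easier proof; this is often called the Erdős–Vizing problem. Without the 4CT, Albertson [1] proved the bound $\frac29$ in 1976, and Cranston and Rabern [5] proved $\frac3{13}$ in 2016. We know of no later improvement in the literature, and the problem is listed as open in [10]. Here we solve it: we prove the following theorem by hand, with no appeal to any coloring result.

**Theorem 1.** *Every planar graph has independence ratio at least $\frac14$.*

We deduce this from a new theorem that is better suited to induction. The *surplus* of $G$ is $s(G)=4\alpha(G)-|G|$. A partition of $V(G)$ into nonempty sets $V_1,\dots,V_k$ is *additive* if $\sum_i\alpha(G[V_i])=\alpha(G)$. A nonempty graph is *prime* if it has no additive partition with two or more parts. Recall that a graph is *$\alpha$-critical* if deleting any edge increases $\alpha$. Connected $\alpha$-critical graphs are prime, since deleting an edge between two parts of an additive partition does not change $\alpha$.

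**Theorem 2.** *Every face of a prime plane graph $G$ is incident with at most $3s(G)+4$ vertices. For every integer $s\ge0$, equality holds for some face of some connected $\alpha$-critical plane graph with surplus $s$.*

By splitting repeatedly, we see that every graph has a *prime partition*, that is, an additive partition whose parts induce prime graphs. The surplus of the graph is the sum of the surpluses of the parts. A prime plane graph other than $K_1$ has a face with at least two vertices, so Theorem 2 gives $3s\ge-2$, and hence $s\ge0$. Thus Theorem 2 implies Theorem 1.

Like the proofs in [1] and [5], ours contracts a connected set and applies minimality to the result. Those proofs work in a triangulation and use Euler's formula to find vertices of low degree. We work along the outer face, as in Thomassen's proof of 5-choosability [12], and we give the vertices on that face extra weight. Deleting an outer vertex of high degree then pays for itself, because its neighbors become outer. Primeness lets us compare a graph with its subgraphs, much as criticality does in the potential method of Kostochka and Yancey [8].

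Section 2 shows the method in a simple form. In Section 3 we prove Theorem 2, assuming a list of lemmas. We first show that every outer vertex of a minimal counterexample has degree 5. We then show the same for the neighbors of these vertices, and finally we reach a contradiction. Section 4 proves the lemmas.

We need some notation. Graphs are simple, and after contracting we discard loops and parallel edges. For $S\subseteq V(G)$, we write $\alpha(S)$ and $s(S)$ for $\alpha(G[S])$ and $s(G[S])$, and we call $S$ *connected* if $G[S]$ is. We abbreviate $S\cup\{v\}$ and $S\setminus\{v\}$ to $S+v$ and $S-v$, and let $N[v]=N(v)+v$.

A vertex of a plane graph $G$ is *outer* if it lies on the outer face, and *inner* otherwise. Let $\ell(G)$ be the number of outer vertices. Subgraphs and minors inherit the drawing, so outer vertices remain outer. A *near-triangulation* is a 2-connected plane graph whose inner faces are triangles.

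A *lobe* of $G$ is a nonempty set $F\subseteq V(G)$ such that $G-F$ is connected and contains an outer vertex of $G$. Whenever $G-F$ is connected, $F^+$ denotes the plane graph formed by contracting $G-F$ to one vertex, which we always call $z$.

Two elementary facts are used throughout. For $\alpha$-critical graphs, part (a) of the first is classical; see [4, 9].

**Lemma 3.** *Let $G$ be prime.*

*(a) $G$ is connected and has no separating clique. So if $G$ is plane and $|G|\ge3$, then $G$ is 2-connected, its outer cycle has no chord, and it has no separating triangle.*

*(b) Let $X$ be a nonempty proper subset of $V(G)$. Every maximum independent set of $G-X$ contains a vertex with a neighbor in $X$. If $X$ is a clique, then $\alpha(G-X)=\alpha(G)$.*

*(c) Let $G'$ be formed from $G$ by deleting an edge or by adding a vertex with any neighbors. If $\alpha(G')=\alpha(G)$, then $G'$ is prime.*

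*Proof.* If either assertion of (b) fails, then $\{X,V(G)\setminus X\}$ is additive.

For (a), suppose that $Q$ is a clique, possibly empty, and that $V(G)\setminus Q$ splits into nonempty sets $P_1,P_2$ with no edge between them. If some $q\in Q$ has $\alpha(P_i+q)>\alpha(P_i)$ for both $i$, then $\alpha(G)>\alpha(G-Q)$, contrary to (b). So we can split $Q$ into sets $Q_1,Q_2$ with $\alpha(P_i+q)=\alpha(P_i)$ for all $q\in Q_i$. Now $\{P_1\cup Q_1,P_2\cup Q_2\}$ is additive.

For (c), an additive partition of $G'$ into two parts restricts to one of $G$, unless one part is just the added vertex. In that case $\alpha(G')=\alpha(G)+1$. ∎

**Lemma 4.** *Let $X$ be a connected set in a connected graph $G$. Suppose that $V(G)\setminus X$ is partitioned into connected sets, two of which, $A_0$ and $A_1$, have neighbors in $X$. The parts can be grouped into two sets $F_0\supseteq A_0$ and $F_1\supseteq A_1$ such that $G-F_0$ and $G-F_1$ are connected.*

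*Proof.* Let $W$ be the vertex set of the component of $G-A_0$ containing $X$. Take $F_0=V(G)\setminus W$ and $F_1=W\setminus X$. ∎

## 2. Weighting the Outer Face: A Warmup

We first use the method to recover Albertson's bound $\frac29$. That bound follows from the next lemma by taking a prime partition, since every prime plane graph other than $K_1$ and $K_2$ has $\ell\ge3$. Nothing later depends on this section.

**Lemma A.** *Every prime plane graph $G$ satisfies $2|G|+\ell(G)-9\alpha(G)\le3$.*

*Proof.* In a plane graph $K$, give outer vertices weight 3 and inner vertices weight 2. Let $\Phi_K(S)$ be the weight of $S$ minus $9\alpha(S)$, and let $\Phi(K)=\Phi_K(V(K))$. Let $H$ be a smallest prime plane graph with $\Phi(H)\ge4$. Let $K$ be any prime plane graph with $3\le|K|\le|H|$.

We show by induction that $\Phi_K(F)\le0$ for every lobe $F$ with $|F|\le|H|-2$. Lemma 3(b) gives $\alpha(F^+)=\alpha(F)$. Let $A$ be the part containing $z$ in a prime partition of $F^+$. Then $A\ne\{z\}$, so $F\setminus A$ is empty or a smaller lobe. Thus $\Phi_K(F)+3\le\Phi(F^+[A])+\Phi_K(F\setminus A)\le3$, as desired.

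Suppose that $K$ has an outer vertex $v$ of degree at most 3. The set $N[v]$ has weight at most 11, and deleting it decreases $\alpha$. So $\Phi(K)\le11-9=2$. In particular, $H$ has no such vertex.

Now let $v$ be an outer vertex of $H$. Since $\alpha(H-v)=\alpha(H)$, we have $\Phi_H(V(H)-v)\ge1$. So $H-v$ has no additive partition into two lobes of $H$. By Lemma 4, a prime partition of $H-v$ has a part $A$ that contains all of $N(v)$. The other parts, if any, together form a lobe, so $\Phi_H(A)\ge1$. The $d(v)-2$ inner neighbors of $v$ are outer in $H[A]$, and hence $3\ge\Phi(H[A])\ge d(v)-1$. Thus every outer vertex of $H$ has degree 4. But then $\Phi(H[A])=3$ and $H[A]$ has an outer vertex of degree at most 3, a contradiction. ∎

## 3. Weighting the Outer Face

From now on, **outer vertices have weight 4 and inner vertices have weight 3**. The *deficit* $D_G(S)$ of a set $S\subseteq V(G)$ is its weight minus $12\alpha(S)$. Equivalently,
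$$D_G(S)=(\text{number of outer vertices of }G\text{ in }S)-3s(S).$$
Let $D(G)=D_G(V(G))=\ell(G)-3s(G)$. Note that $D(G[S])-D_G(S)$ is the number of vertices that are outer in $G[S]$ but not in $G$.

Any face can be made the outer face. So the inequality in Theorem 2 says that $D(G)\le4$ for every prime plane graph $G$. Suppose that this is false. Fix a prime plane graph $H$ with $D(H)\ge5$ that has the fewest vertices and, subject to that, the most edges. Clearly $|H|\ge3$. As in the introduction, every planar graph with fewer vertices than $H$ has nonnegative surplus.

In this section and the next, **$K$ denotes a prime plane graph with $|K|\le|H|$, and lobes are required to have at most $|H|-2$ vertices**. The last condition is automatic when $|K|<|H|$. A lobe is *tight* if it has deficit 0 and is not the disjoint union of two lobes of deficit 0. Thus every lobe of deficit 0 can be partitioned into tight lobes.

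Here are the lemmas that we need. Their proofs are in Section 4, and use nothing from the rest of this section.

**Lemma 5.** *Let $F$ be a proper subset of $V(K)$ such that $K-F$ is connected and $|F|\le|H|-2$. Then $D_K(F)\le1$. If $F$ is a lobe, then $D_K(F)\le0$ and $s(F)\ge1$.*

**Lemma 6.** *If $F$ is a tight lobe of $K$, then $F^+$ is prime and $D(F^+)=4$. The outer vertices of $F^+$ are $z$ and the outer vertices of $K$ in $F$.*

**Lemma 7.** *If $K$ has an outer vertex of degree at most 3, then $D(K)\le3$. If it has two nonadjacent such vertices, then $D(K)\le2$.*

**Lemma 8.** *Let $K$ be a near-triangulation with an outer vertex $x$. Suppose that $K-x$ has no additive partition into two lobes of $K$. Then there is a set $A$, with $N(x)\subseteq A\subseteq V(K)-x$, such that $K[A]$ is prime and one of the following holds.*

*(i) $K[A]=K-x$.*

*(ii) $D(K[A])>D(K-x)$, and $K-x$ has an additive partition into $A$ and a lobe of $K$.*

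**Lemma 9.** *Let $F$ be a tight lobe of a near-triangulation $K$. Then $K[F]$ is a near-triangulation, and it contains everything of $K$ inside its outer cycle. This cycle consists of two paths with the same two* ends*:*

- *the* coast*, a subpath of the outer cycle of $K$ that consists of the $3s(F)$ outer vertices of $K$ in $F$; and*
- *the* rim*, an induced path that consists of the vertices of $F$ with a neighbor in $K-F$.*

*Let $m$ be the number of internal vertices of the rim, so that $D(K[F])=m$. Let $e$ be the number of ends with exactly three neighbors in $F$.*

*(a) We have $m\ge2$, and each end has at least three neighbors in $F$. Exactly $m+1$ inner faces of $K$ have exactly one vertex outside $F$.*

*(b) For each end $c$, some maximum independent set of $K[F]$ meets the rim only in $c$.*

*(c) We have $m+e\le4$. If equality holds, then $K[F]$ is prime.*

*(d) If $s(F)=1$, then $K[F]$ is prime.*

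**Lemma 10.** *Let $F\subseteq V(H)$. Suppose that $H-F$ is connected, has at least two vertices, and contains exactly $j$ outer vertices of $H$. If $G$ is a prime plane graph with $|G|<|H|$ and $\ell(G)\ge j$, then $s(G)+s(F)>s(H)$.*

**Lemma 11.** *$H$ is a near-triangulation.*

When $K$ is a subgraph of $H$, we call a vertex *new* if it is outer in $K$ and inner in $H$.

**Lemma 12.** *Let $K=H-Y$ be a prime near-triangulation, where $Y$ is connected and contains an outer vertex of $H$. No tight lobe of $K$ has a coast that consists of just three vertices, all new.*

*Proof of Theorem 2.* We reach a contradiction through a sequence of claims. Let $\ell=\ell(H)$.

**Claim 1.** *We have $D(H)=5$. Every outer vertex $v$ of $H$ has degree 5, and $H-v$ is prime with $D(H-v)=4$.*

Let $v$ be an outer vertex. Lemma 7 gives $d(v)\ge4$. By Lemma 3(b), $D_H(V(H)-v)=D(H)-4>0$. So, by Lemma 5, $H-v$ has no additive partition into two lobes. Lemma 8 gives a prime induced subgraph $G_v$ of $H-v$ that contains $N(v)$. Since $v$ has $d(v)-2$ inner neighbors,
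$$4\ge D(G_v)\ge D(H-v)=D(H)+d(v)-6.\tag{1}$$
Hence $d(v)\le5$.

Suppose that all outer vertices have degree 4. The two outer neighbors of $v$ have degree at most 3 in $G_v$, so Lemma 7 and (1) give $D(G_v)=3$ and $D(H)=5$. Now $\ell\equiv2\pmod3$, so $\ell\ge5$ and these two neighbors are nonadjacent. This contradicts the second part of Lemma 7.

So some outer vertex $v$ has degree 5. Equality holds throughout (1), so $D(H)=5$ and, by Lemma 8, $G_v=H-v$. By Lemma 7, the outer neighbors of $v$ have degree at least 4 in $H-v$, and so they have degree 5 in $H$. Continuing around the outer cycle proves the claim.

In particular, $\ell\equiv2\pmod3$ and $\ell\ge5$. Let the outer cycle be $v_0v_1\cdots v_{\ell-1}$, with subscripts modulo $\ell$. Denote the neighbors of $v_i$, in order, by $v_{i-1},t_{i-1},a_i,t_i,v_{i+1}$; see Figure 1.

```
                  outer face
  v(-1) --------- v0 ---------- v1 ---------- v2
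       \        /  |  \      /   |  \       /
        \      /   |   \    /    |   \     /
         t(-1) -- a0 --- t0 --- a1 --- t1
```

*Figure 1: The outer cycle of $H$ and its neighbors.*

The outer cycle of the near-triangulation $H-v_i$ has $t_{i-1}a_it_i$ in place of $v_i$, and it has no chord. So the only outer neighbor of $a_i$ is $v_i$, and the only outer neighbors of $t_i$ are $v_i$ and $v_{i+1}$. Thus the $2\ell$ vertices $a_i,t_i$ are distinct. Lemma 7, applied to $H-v_i$, shows that each has degree at least 5 in $H$. Below, $d(\cdot)$ always means degree in $H$.

**Claim 2.** *No two of the vertices $a_i$ are adjacent.*

An edge $a_ia_{i+1}$ would form a separating triangle with $t_i$, since $d(t_i)\ge5$. So suppose that $a_0a_j$ is an edge, where $2\le j\le\ell-2$. The set $Z=\{v_0,a_0,a_j,v_j\}$ induces a path. A component of $H-Z$ with no outer vertex would be surrounded by a cycle in $Z$. Hence $H-Z$ has exactly two components, with vertex sets $P_1$ and $P_2$. One contains $t_0$ and $t_{j-1}$, and the other contains $t_j$ and $t_{-1}$. So each vertex of $Z$ has neighbors in both.

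Let $K=H-v_0$ and $K'=H-v_j$, and let $D_i=D_H(P_i)$. Each $P_i$ is a lobe of $K$ and of $K'$, with deficit $D_i+1$ in both. So $D_i\le-1$. Since $Z$ has weight 14,
$$5=D_1+D_2+14-12\bigl(\alpha(H)-\alpha(P_1)-\alpha(P_2)\bigr).$$
The expression in parentheses is a nonnegative integer, so it is 0, and $D_1+D_2=-9$. By symmetry, assume that $D_2\ge-4$.

Say that $P_i$ *blocks* a vertex $q\in Z$ if $\alpha(P_i+q)=\alpha(P_i)$. Since $\alpha(H)=\alpha(P_1)+\alpha(P_2)$, each vertex of $Z$ is blocked by $P_1$ or by $P_2$. If $P_2$ blocks $q\in\{a_0,v_j\}$, then $P_2+q$ is a lobe of $K$ with deficit $D_2+1+4>0$, contrary to Lemma 5. The same argument in $K'$ applies to $a_j$ and $v_0$. So $P_1$ blocks all of $Z$. Since $a_jv_j$ is an edge, the lobe $P_1+a_j+v_j$ of $K$ has deficit $D_1+1+7$. Thus $D_1\le-8$, and since $D_2\le-1$, we get $D_1=-8$.

The maximal independent subsets of $Z$ are $\{a_0,v_j\}$, $\{v_0,a_j\}$ and $\{v_0,v_j\}$. We show that each such set $S$ has $\alpha(P_1\cup S)>\alpha(P_1)$. Suppose not. In the first two cases, $P_1\cup S$ is a lobe of $K$ or $K'$ with deficit 1, which is impossible. In the third case, $P_1\cup S$ is a lobe of $H$ with deficit 0, so $v_0$ lies in a tight lobe $F\subseteq P_1\cup S$. But $v_0$ has at most two neighbors in $F$, so it has degree at most 3 in $F^+$. This contradicts Lemmas 6 and 7.

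Since $P_1$ blocks each vertex of $S$, an independent subset of $P_1\cup S$ of size $\alpha(P_1)+1$ contains both vertices of $S$. So $P_1$ contains an independent set of size $\alpha(P_1)-1$ with no neighbor in $S$. Therefore every independent set of $H-P_1$ can be extended by $\alpha(P_1)-1$ vertices, which gives
$$D_H(V(H)\setminus P_1)\ge D(H)-D_1-12=1.$$
But $V(H)\setminus P_1$ is a lobe, contrary to Lemma 5.

**Claim 3.** *Every lobe of $H$ has deficit at most $-1$.*

Otherwise $H$ has a tight lobe $F$, say with coast $v_1\cdots v_j$. Since $j=3s(F)$ and $\ell\equiv2\pmod3$, we have $3\le j\le\ell-2$.

Suppose that $v_j$ has four neighbors in $F$, so that its only neighbor outside $F$ is $v_{j+1}$. Let $S=V(H)\setminus(F+v_{j+1})$. By Lemma 9(b), some maximum independent set of $H[F]$ has no neighbor in $S$. So $\alpha(H)\ge\alpha(F)+\alpha(S)$, and the lobe $S$ has deficit at least $5-0-4=1$, a contradiction.

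Hence $v_j$ has exactly three neighbors in $F$, and by symmetry so does $v_1$. Lemma 9(a,c) gives $m=2$. The neighbors of $v_j$ in $F$ are consecutive around $v_j$, starting on the coast and ending on the rim. So they are $v_{j-1},t_{j-1},a_j$, and similarly for $v_1$. Thus the rim is $v_1a_1a_jv_j$, contrary to Claim 2.

The next four claims share one setting. We have a prime near-triangulation $K=H-Y$, where $Y$ is connected and contains an outer vertex of $H$. We also have a lobe $R$ of $K$ with $D_K(R)=0$, such that some vertex of $K-R$ has a neighbor in $Y$. We partition $R$ into tight lobes of $K$. Each of these is also a lobe of $H$. So Lemma 9, Claim 3 and Lemma 12 give the following.

> $(*)$ The coasts of these tight lobes partition the outer vertices of $K$ in $R$ into paths whose orders are multiples of 3. Every coast contains a new vertex. No coast consists of just three new vertices.

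By Lemma 3(b), if $D(K)=4$, then deleting one outer vertex of $K$ leaves a lobe of deficit 0.

**Claim 4.** *If $d(t_{i-1})=d(t_i)=5$, then $d(a_i)=5$.*

Take $i=0$. Let $K=H-v_0$ and $R=V(K)-a_0$. If $R$ is tight, then its rim is $N_K(a_0)$, so $m=d(a_0)-3$. Its ends are $t_{-1}$ and $t_0$, so $e=2$. Now Lemma 9(c) gives $d(a_0)=5$.

Suppose instead that $R$ is not tight. Its only new vertices are $t_0$ and $t_{-1}$. By $(*)$, it splits into two tight lobes $F_1$ and $F_2$, with coasts $t_0v_1\cdots v_j$ and $v_{j+1}\cdots v_{-1}t_{-1}$. Since $R$, $F_1$ and $F_2$ all have deficit 0, we have $\alpha(F_1)+\alpha(F_2)=\alpha(R)=\alpha(K)$.

By symmetry, assume that $t_j\notin F_1$. Then both ends of $F_1$ have exactly three neighbors in $F_1$. So, as in Claim 3, its rim has the form $t_0qa_jv_j$. Let $P$ consist of the vertices of $F_1$ not on the rim. Lemmas 3(b) and 9(b) give $\alpha(P)=\alpha(F_1)-1$, so $D_K(P)=0-14+12=-2$. The set $P+a_j$ is a lobe of $K$, so its deficit cannot be 1. Thus $\alpha(P+a_j)=\alpha(F_1)$.

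Hence some maximum independent set $I_1$ of $K[F_1]$ meets its rim only in $a_j$. By Lemma 9(b), some maximum independent set $I_2$ of $K[F_2]$ meets its rim only in $v_{j+1}$. By Claim 2, the vertices $a_0,a_j,v_{j+1}$ are pairwise nonadjacent. So $I_1\cup I_2\cup\{a_0\}$ is an independent set of size $\alpha(K)+1$ in $K$, a contradiction.

**Claim 5.** *Each $t_i$ has degree at most 6. If $d(t_i)=6$, then $d(a_i)\ge6$ and $d(a_{i+1})\ge6$, and $H-v_i-t_i$ is a prime near-triangulation with $D=3$.*

Take $i=0$. Let $K=H-v_0$ and $R=V(K)-t_0$. The coast containing $a_0$ also contains $t_{-1}$, and $R$ has no other new vertex. So $R$ is tight by $(*)$. It has $m=d(t_0)-3$, and its ends are $a_0$ and $v_1$. The end $v_1$ has three neighbors in $R$, and so does $a_0$ if $d(a_0)=5$. Lemma 9(c) now gives everything except the bound on $d(a_1)$, which follows by symmetry.

**Claim 6.** *If $d(t_i)=6$, then $d(a_i)=d(a_{i+1})=6$ and $d(t_{i-1})=d(t_{i+1})=5$. Further, $H-N[v_{i+1}]$ is a prime near-triangulation with $D=4$.*

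Take $i=0$, and let the neighbors of $t_0$ be $v_0,a_0,p,p',a_1,v_1$, in order. Let $K=H-v_0-t_0$, so $D(K)=3$. The set $X=N_K[v_1]=\{a_1,v_1,v_2,t_1\}$ has weight 15 in $K$; here $t_1$ is inner because the outer cycle of $K$ has no chord. Let $R=V(K)\setminus X=V(H)\setminus N[v_1]$. Since $\alpha(R)\le\alpha(K)-1$, we have $D_K(R)\ge3-15+12=0$. Equality holds by Lemma 5.

The outer vertices of $K$ in $R$ are, in order,
$$p',\ p,\ a_0,\ t_{-1},\ v_{-1},\ \dots,\ v_3,$$
and just the first four are new. By $(*)$, the coast containing $p'$ has at least six vertices, so there is no other coast. Thus $R$ is tight.

We count the inner faces of $K$ with exactly one vertex in $X$. There are $d(a_1)-4$ at $a_1$, there are $d(t_1)-4$ at $t_1$, there are two at $v_2$, and there are none at $v_1$. So Lemma 9(a,c) gives
$$m=d(a_1)+d(t_1)-7\le4.$$
Since $d(a_1)\ge6$ and $d(t_1)\ge5$, we get $d(a_1)=6$, $d(t_1)=5$ and $m=4$. By Lemma 9(c), $K[R]$ is prime. The degrees of $a_0$ and $t_{-1}$ follow by symmetry. For later use, note that the two faces counted at $v_2$ give the rim edges $a_2t_2$ and $t_2v_3$. So the rim has the form $p'qq'a_2t_2v_3$.

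**Claim 7.** *Every $t_i$ and every $a_i$ has degree 5.*

By Claims 4 and 5, it suffices to rule out $d(t_0)=6$. Suppose that this holds, and keep the names $p,p',q,q'$ from Claim 6. Let $K=H-N[v_1]$, so $D(K)=4$. The outer vertex $a_2$ of $K$ has degree at least 4 in $K$ by Lemma 7, and it has lost its neighbors $v_2$ and $t_1$. So $d(a_2)\ge6$. Since $d(t_1)=5$, Claims 4 and 5 give $d(t_2)=6$. Now Claim 6 gives $d(a_2)=6$.

Let $R=V(K)-t_2$. The outer vertices of $K$ in $R$ are, in order,
$$a_2,\ q',\ q,\ p',\ p,\ a_0,\ t_{-1},\ v_{-1},\ \dots,\ v_3,$$
and just the first seven are new. By $(*)$, the coast containing $a_2$ has at least six vertices.

Suppose that it has exactly six. Then $a_0$ and $t_{-1}$ are ends of different tight lobes. Each has degree at most 4 in $K$, since $d(a_0)=6$ and $d(t_{-1})=5$. They are adjacent, and they have a common neighbor in $K$, which cannot lie in both lobes. So one of them has at most two neighbors in its own lobe, contrary to Lemma 9(a).

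Hence this coast contains all seven new vertices, and $R$ is tight by $(*)$. The neighbors of $t_2$ in $K$ are consecutive around $t_2$, running from $a_2$ to $v_3$. So they are all its neighbors in $H$ except $v_2$, and $m=3$. The ends $a_2$ and $v_3$ have degree at most 4 in $K$, so $e=2$. This contradicts Lemma 9(c).

**Claim 8.** *The graph $H$ does not exist.*

Let $y$ be the neighbor of $t_0$ other than $a_0,v_0,v_1,a_1$. Denote the neighbors of $a_0$, in order, by $t_{-1},v_0,t_0,y,x_0$, and those of $a_1$ by $t_1,v_1,t_0,y,x_1$. The set $X=N[a_0]\cup N[a_1]$ is connected and has exactly two outer vertices. Since $a_0$ and $a_1$ are nonadjacent, $\alpha(H-X)\le\alpha(H)-2$. If $|X|\le9$, then the lobe $V(H)\setminus X$ has deficit at least $5-29+24=0$, contrary to Claim 3. So the ten named vertices of $X$ are distinct.

Let $X_0=\{v_0,a_0,x_0,t_{-1}\}$ and $X_1=\{v_1,a_1,x_1,t_1\}$. The only nonadjacent pair in $X_i$ is $\{v_i,x_i\}$. Form $H'$ by deleting $t_{-1},t_0,t_1,y$ and contracting each path $v_ia_ix_i$ to an outer vertex $w_i$. Given an independent set of $H'$, for each $i\in\{0,1\}$ we replace $w_i$ by $v_i$ and $x_i$ if $w_i$ is present, and we add $a_i$ if it is not. The result is independent in $H$, so $\alpha(H')\le\alpha(H)-2$. Since $|H'|=|H|-8$, we get $s(H')\le s(H)$.

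Take a prime partition of $H'$, and let $A_i$ be the part containing $w_i$. Suppose that $A_0=A_1$, and let $F=V(H')\setminus A_0$. Then $H-F$ is connected and $s(H'[A_0])+s(F)=s(H')\le s(H)$, contrary to Lemma 10.

So $A_0\ne A_1$. The set $B_i=(A_i-w_i)\cup X_i$ is connected in $H$. An independent subset of $B_i$ meets $X_i$ in at most one vertex or in $\{v_i,x_i\}$, so $\alpha(B_i)\le\alpha(H'[A_i])+1$. Thus $B_0$, $B_1$ and the remaining parts partition $V(H)\setminus\{t_0,y\}$ into connected sets whose independence numbers sum to at most $\alpha(H)$. Both $B_0$ and $B_1$ contain an outer vertex adjacent to $t_0$. So Lemma 4 groups these sets into two lobes $F_0$ and $F_1$ of $H$, and
$$D_H(F_0)+D_H(F_1)\ge D(H)-3-3=-1.$$
This contradicts Claim 3, and proves the inequality in Theorem 2.

It remains to show that the inequality is sharp. The square antiprism has vertex set $\mathbb Z_8$, with $i$ adjacent to $i\pm1$ and $i\pm2$. It is planar, has $\alpha=2$ and $s=0$, and has a face of length 4. The sets $\{0,1,4\}$ and $\{0,2,5\}$ show that it is $\alpha$-critical.

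For larger $s$ we use Hajós's construction [6]. Let $G_1$ and $G_2$ be 2-connected $\alpha$-critical plane graphs with outer edges $x_1y_1$ and $x_2y_2$, and let $\alpha_i=\alpha(G_i)$. Form $G$ by deleting these two edges, identifying $x_1$ with $x_2$, and adding the edge $y_1y_2$. An independent set of $G$ omits $y_1$ or $y_2$, which gives $\alpha(G)\le\alpha_1+\alpha_2$.

We check that deleting any edge $f$ creates an independent set of size $\alpha_1+\alpha_2+1$. Let $J_i$ be an independent set of size $\alpha_i+1$ in $G_i-x_iy_i$. If $f=y_1y_2$, use $J_1\cup J_2$. Otherwise, say $f\in E(G_1)$, and let $I$ be an independent set of size $\alpha_1+1$ in $G_1-f$. If $x_1\in I$, use $I\cup J_2$. If not, add to $I$ an independent set of size $\alpha_2$ in $G_2-x_2-y_2$, which exists by Lemma 3(b).

So $G$ is $\alpha$-critical, with $s(G)=s(G_1)+s(G_2)+1$. It is 2-connected and can be drawn with $\ell(G)=\ell(G_1)+\ell(G_2)-1$. Joining $s+1$ antiprisms in this way gives surplus $s$ and a face of length $3s+4$. ∎

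## 4. Reducibility

We now prove Lemmas 5–12. The first three hold for all prime plane graphs $K$ with $|K|\le|H|$. The next two concern near-triangulations, and the last three concern $H$ itself.

*Proof of Lemma 5.* We use induction on $|F|$. The empty set has deficit 0, so assume that $F\ne\emptyset$. By Lemma 3(b), $\alpha(F^+)=\alpha(F)$. Since $|F^+|<|H|$, we get $s(F)=s(F^+)+1\ge1$.

Let $A$ be the part containing $z$ in a prime partition of $F^+$, and let $F'=F\setminus A$. Since $\alpha(F^+)=\alpha(F)$, we have $A\ne\{z\}$, so $|F'|<|F|$. Since $A$ is connected, so is $K-F'$. Give the vertices of $F$ their weights in $K$. Give $z$ weight $\omega=4$ if $F$ is a lobe, and weight $\omega=3$ otherwise. Let $\delta$ be the resulting weight of $A$ minus $12\alpha(F^+[A])$. Every vertex of weight 4 is outer in $F^+$. Hence
$$D_K(F)+\omega=\delta+D_K(F')\qquad\text{and}\qquad\delta\le D(F^+[A])\le4.\tag{2}$$

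If $A$ has a vertex of weight 4, then $F'$ is empty or a lobe. So $D_K(F')\le0$ and $D_K(F)\le4-\omega$. This covers the case that $F$ is a lobe. Otherwise $\delta=-3s(F^+[A])\le0$ and $D_K(F')\le1$, so again $D_K(F)\le1$. ∎

To handle equality in Lemma 5, we use two observations.

**(O1)** *If $F$ is a lobe of $K$ with deficit 0, then every component of $K[F]$ contains an outer vertex of $K$.*

Each component is a lobe, and their deficits sum to 0. By Lemma 5, each has deficit 0 and positive surplus, so each contains an outer vertex.

**(O2)** *Let $G$ be a plane graph with a prime induced subgraph $G[A]$, all of whose outer vertices are outer in $G$. If a component $Q$ of $G-A$ contains an outer vertex of $G$, then the neighbors of $Q$ in $A$ form a clique.*

This is clear if $|A|\le2$. Otherwise $Q$ lies outside the outer cycle $C$ of $G[A]$, so its neighbors lie on $C$. Suppose that two of them are nonadjacent, and join them by a path through $Q$. This path and one of the two arcs of $C$ between them enclose an internal vertex of the other arc. That vertex is outer in $G[A]$ but not in $G$, a contradiction.

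*Proof of Lemma 6.* Keep the notation from the proof of Lemma 5. Since $D_K(F)=0$, (2) gives $D_K(F')=0$ and $\delta=D(F^+[A])=4$. So the outer vertices of $F^+[A]$ are exactly its vertices of weight 4. It suffices to show that $F'=\emptyset$.

Suppose not, and let $Q$ be a component of $K[F']$. By (O1) and (O2), the neighbors of $Q$ in $F^+$ form a clique. If $z$ is not among them, then this clique separates $K$, contrary to Lemma 3(a). So every such $Q$ has a neighbor in $K-F$, and hence $A-z$ is a lobe of $K$. Lemma 3(b) gives $\alpha(A-z)=\alpha(F^+[A])$, so $D_K(A-z)=\delta-4=0$. Thus $F$ is the disjoint union of the lobes $A-z$ and $F'$, both of deficit 0. This contradicts tightness. ∎

*Proof of Lemma 7.* We may assume that $|K|\ge3$, since $K_1$ and $K_2$ have negative deficit. Let $v$ be an outer vertex of degree at most 3. The outer cycle has no chord, so $N[v]$ has weight at most 15. The set $R=V(K)\setminus N[v]$ is empty or a lobe, and $\alpha(R)\le\alpha(K)-1$. Thus
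$$D(K)\le D_K(R)+15-12\le3.$$

Suppose that $D(K)=3$ and that $R$ contains another outer vertex $v'$ of degree at most 3. Then $D_K(R)=0$, so $v'$ lies in a tight lobe $F$. By Lemma 6, $F^+$ is prime with $D(F^+)=4$. But $v'$ is an outer vertex of degree at most 3 in $F^+$, contrary to the previous paragraph. ∎

*Proof of Lemma 8.* Take a prime partition of $K-x$. If two parts meet $N(x)$, then Lemma 4 gives an additive partition into two lobes. So one part $A$ contains $N(x)$. Let $F'$ be the union of the other parts. If $F'=\emptyset$, then (i) holds. Otherwise $F'$ is a lobe of $K$.

The outer vertices of $K-x$ are the neighbors of $x$ and the remaining outer vertices of $K$. So $F'$ has the same deficit in $K-x$ as in $K$, and
$$D(K-x)=D_{K-x}(A)+D_K(F')\le D(K[A]).$$
Suppose that equality holds. Then $D_K(F')=0$, and every outer vertex of $K[A]$ is outer in $K-x$. Let $Q$ be a component of $K[F']$. By (O1) and (O2), the neighbors of $Q$ in $A$ form a clique. This clique separates $Q$ from $x$ in $K$, a contradiction. So (ii) holds. ∎

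*Proof of Lemma 9.* Let $X=V(K)\setminus F$. Since $D_K(F)=0$, the set $F$ contains exactly $3s(F)\ge3$ outer vertices of $K$. By Lemma 6, $F^+$ is prime, so $F$ is connected.

Suppose that $q$ is a cut vertex of $K[F]$. If $q$ has a neighbor in $X$, then $\{q,z\}$ is a separating clique of $F^+$. If not, then $N_K(q)$ is a connected subset of $F$, so $q$ is not a cut vertex after all. Hence $K[F]$ is 2-connected; let $C$ be its outer cycle. The set $X$ is connected and contains an outer vertex, so it lies outside $C$. Thus $K[F]$ is a near-triangulation containing everything inside $C$.

Since $F$ and $X$ are both connected, they do not interlace on the outer cycle of $K$. So the outer vertices of $K$ in $F$ form a subpath of that cycle. This is the coast, and it is also a subpath of $C$. Its ends $c,c'$ have neighbors in $X$. By Lemmas 6 and 3(a), the coast and $z$ form the outer cycle of $F^+$, which has no chord. So $c$ and $c'$ are nonadjacent, and no internal vertex of the coast has a neighbor in $X$.

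A vertex of $C$ that is not on the coast is inner in $K$. It is surrounded by the cycle of its neighbors, so one of them lies in $X$. Hence the neighbors of $z$ are exactly the vertices of the other $c,c'$-path in $C$. This is the rim. It follows that $F^+$ is a near-triangulation. The rim is induced, since $cc'$ is not an edge and any other chord would form a separating triangle with $z$.

(a) By Lemma 7, each of $z,c,c'$ has degree at least 4 in $F^+$. This gives the first two assertions. The inner faces of $K$ with exactly one vertex in $X$ are the faces outside $C$ along the $m+1$ edges of the rim.

(b) Deleting the edge $zc$ from $F^+$ makes the rim neighbor of $c$ outer. If $\alpha$ were unchanged, then $F^+-zc$ would be prime by Lemma 3(c), and would have deficit 5. This contradicts the choice of $H$. So $F^+-zc$ has an independent set of size $\alpha(F)+1$. It contains both $z$ and $c$, and removing $z$ gives the desired set.

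(c) A lobe of $F^+$ that avoids $z$ is a lobe of $K$ with the same deficit. Since $F$ is tight, Lemma 5 shows that $F^+-z$ has no additive partition into two lobes of $F^+$. So Lemma 8, applied to $F^+$ and $z$, gives a set $A\subseteq F$ containing the rim such that $K[A]$ is prime. Further, $D(K[A])\ge m$, with equality only if $A=F$. The ends are nonadjacent outer vertices of $K[A]$. So the minimality of $H$ and Lemma 7 give $D(K[A])\le4-e$, and (c) follows.

(d) Suppose that $s(F)=1$ and $A\ne F$. By Lemmas 8 and 5, $s(A)=s(F)-s(F\setminus A)\le0$. The outer cycle of $K[A]$ contains all vertices of the rim, which is an induced path on at least four vertices. So this cycle has length at least 5. Now $D(K[A])\ge5$, a contradiction. ∎

*Proof of Lemma 10.* If $j\ge1$, then $3s(F)\ge\ell(H)-j$ by Lemma 5, and $3s(G)\ge j-4$ by minimality. If $j=0$, then $3s(F)\ge\ell(H)-1$ by Lemma 5, and $s(G)\ge0$. In both cases,
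$$3s(G)+3s(F)\ge\ell(H)-4>3s(H).\qquad∎$$

*Proof of Lemma 11.* By Lemma 3(a), $H$ is 2-connected. Suppose that some inner face has four consecutive vertices $u_1,u_2,u_3,u_4$. By planarity, $u_1u_3$ and $u_2u_4$ are not both edges; say $u_1u_3$ is not. Form $H'$ by adding this edge inside the face. Then $s(H')\le s(H)$ and $D(H')\ge5$. By our choice of $H$, the graph $H'$ is not prime.

Take a prime partition of $H'$. The vertices $u_1$ and $u_3$ lie in the same part $A$, since otherwise the partition is additive in $H$. Let $F=V(H)\setminus A$, so $s(H'[A])+s(F)\le s(H)$.

If $|A|\ge3$, then $H'[A]$ is 2-connected. So $H[A]$ is connected, contrary to Lemma 10. Thus $A=\{u_1,u_3\}$, and $\alpha(F)\le\alpha(H)-1$. The connected set $\{u_1,u_2,u_3\}$ has weight at most 12, so $D_H(F-u_2)\ge5-12+12=5$. This contradicts Lemma 5. ∎

*Proof of Lemma 12.* Suppose that $F$ is such a tight lobe. Then $s(F)=1$, and all vertices of $F$ are inner in $H$. By Lemma 9, $H[F]$ is a prime near-triangulation whose outer cycle $C$ has length $m+3\ge5$. The rest of $H$ lies outside $C$. Our plan is to replace $F$ by a triangle.

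Call a vertex $c$ of $C$ *good* if some maximum independent set $I_c$ of $H[F]$ meets $C$ exactly in $c$. We show that every edge $qq'$ of $C$ has a good end. Add to $H[F]$ a vertex adjacent to all of $V(C)\setminus\{q,q'\}$, drawn so that the outer cycle has length 5. If this does not increase $\alpha$, then the resulting graph is prime by Lemma 3(c), and has surplus 0 and deficit 5. Since it is smaller than $H$, this is impossible. So some maximum independent set of $H[F]$ avoids $V(C)\setminus\{q,q'\}$. It meets $C$, by Lemma 3(b) applied to $H$. Thus $q$ or $q'$ is good.

Since $C$ has length at least 5, we can choose a set $T$ of three good vertices. Form a plane graph $H'$ from $H$ by deleting $F\setminus T$ and making $T$ a triangle, drawn along $C$. Let $I$ be an independent set of $H'$, and choose $c\in T$ with $I\cap T\subseteq\{c\}$. The set $I\cup(I_c-c)$ is independent in $H$. So $\alpha(H')\le\alpha(H)-\alpha(F)+1$, and hence
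$$s(H')\le s(H)-s(F)+1=s(H).$$

Since $C$ has no chord, every inner face of $H[F]$ has a vertex inside $C$, and two inner faces that share an edge share such a vertex. So the vertices inside $C$ form a connected set, and every vertex of $C$ has a neighbor in it. In particular, $F\setminus T$ is connected and contains a neighbor of each vertex of $T$.

Take a prime partition of $H'$, and let $A$ be a part with as many vertices of $T$ as possible. Let $S=V(H')\setminus A$. Every other part has at most one vertex of $T$, so it induces the same graph in $H$ as in $H'$. Hence
$$s(H'[A])+s(H[S])\le s(H')\le s(H).$$
The graph $H-S$ has vertex set $A\cup(F\setminus T)$. It is connected, since each vertex of $A$ is joined to $T$ by a path in $H[A]$. This contradicts Lemma 10. ∎

## Acknowledgments

This work started from the paper of Cranston and Rabern [5], which builds on that of Albertson [1]. Contracting a connected set and applying minimality is the basic step of both papers. The double contraction in Claim 8 is the reduction they use for two nonadjacent vertices of degree 5 with two common neighbors. Strengthening the hypothesis along the outer face follows Thomassen [12], and Lemma 5 and Claim 3 play the role of the bounds on the potential of proper subgraphs in [8].
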